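\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\law}{\operatorname{law}}\newcommand{\diam}{\operatorname{diam}}

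\begin{document}

\title[Statistical properties from specification]{Statistical properties of equilibrium states for systems with nonuniform specification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the specification method for uniqueness of equilibrium states also yields their statistical properties. Let $f$ be a continuous map of a compact metric space, with a H\"older potential. Suppose that its orbit segments admit a Climenhaga--Thompson decomposition whose good segments are hyperbolic in a metric sense. We prove that the equilibrium state is Bernoulli, has exponential decay of correlations and satisfies the central limit theorem. No differentiability, expansivity or Markov structure is assumed. The result applies to every expansive homeomorphism with specification, and to $C^1$-open sets of Ma\~n\'e and Bonatti--Viana diffeomorphisms.
\end{abstract}

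\maketitle

\section{Introduction}

There are two classical ways to study the equilibrium states of a hyperbolic system. The first goes through a Markov partition and the spectrum of a transfer operator. It gives uniqueness, exponential decay of correlations and limit theorems. The second, due to Bowen \cite{Bow74}, uses only expansivity and the specification property. It is much easier to apply, and it gives uniqueness but no rate of mixing. Climenhaga and Thompson \cite{CT12,CT16} showed that specification is needed only on a collection of good orbit segments, provided that the obstructions carry less pressure. Their criterion, refined in \cite{PYY22}, has become one of the main tools beyond uniform hyperbolicity. For instance, it gives uniqueness for the robustly transitive diffeomorphisms of Ma\~n\'e and of Bonatti and Viana \cite{CFT18,CFT19}.

Castro and Nascimento \cite{CN16} studied decay of correlations and the central limit theorem for partially hyperbolic attractors, using cones of functions. They assume either a semiconjugacy with a nonuniformly expanding map as in \cite{CV13}, or a Markov partition. Their stated motivation is that the softer arguments, those of Climenhaga, Fisher and Thompson among them, do not reach statistical properties. The purpose of the present paper is to remove this limitation. We prove that the hypotheses checked in the specification approach already imply exponential mixing.

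Let us describe what was known. Ledrappier \cite{Led77} proved the K-property in Bowen's setting. Call and Thompson \cite{CaT22,Cal22} extended it to decompositions of a special form. Neither result gives a rate. The closest earlier work is that of Climenhaga \cite{Cli18}, who built a tower with exponential tails for shift spaces with nonuniform specification. His construction is restricted to subshifts, and it needs an additional condition on overlaps of good words. In a different direction, Buzzi, Crovisier and Sarig \cite{BCS25} obtained exponential mixing from strong positive recurrence, and proved this property for $C^\infty$ surface diffeomorphisms of positive entropy. Their results have been extended to equilibrium states \cite{LY26} and, under an entropy gap, to higher dimensions \cite{BLT26}. That theory rests on Pesin charts and needs a H\"older derivative. To our knowledge, no rate of mixing, central limit theorem or Bernoulli property was available under the Climenhaga--Thompson hypotheses, or even for the maximal entropy measure of a general expansive homeomorphism with specification.

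We do not build a tower. We code orbits by a partition of unity, which turns the potential and the boundaries of the coding into weights on words. The measure is constructed from two one-sided measures of Hausdorff type, following an idea of Climenhaga, Pesin and Zelerowicz \cite{CPZ19} and of Climenhaga and Day \cite{CD25,CD26}. The counting in Lemma \ref{l.count} follows \cite{Bow74,CT12}. A Baire argument, modelled on Bertrand's proof \cite{Ber88} that shifts with specification have a synchronizing word, gives a set of pasts and a set of futures that can be joined freely.

Here the main difficulty appears. Shadowing alters the ends of an orbit segment, so membership in these sets cannot be read from any finite window. We show that it can nevertheless be predicted from a finite window at most times, outside an event of exponentially small probability. This gives an approximate Markov property with exponential error. A coupling, in the spirit of \cite{BFG99}, then gives exponential mixing.

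Section \ref{s.context} contains the statements and examples. Sections \ref{s.measure}--\ref{s.coupling} treat weighted words. Section \ref{s.coding} constructs the coding. In Sections \ref{s.unique} and \ref{s.decay} we prove uniqueness and the statistical properties, and in Section \ref{s.appl} the corollaries.

\section{Context and statement of the main results}\label{s.context}

We work in two settings. The first is dynamical. The second is combinatorial, and the first will be reduced to it.

\medskip
\noindent{\bf First Setting.}
Let $f$ be a continuous map of a compact metric space $(X,d)$, and let $\phi:X\to\mathbb R$ be H\"older with exponent $\alpha\in(0,1]$. Write $S_n\phi=\sum_{k<n}\phi\circ f^k$ and
$$B_n(x,\delta)=\{y: d(f^kx,f^ky)\le\delta \text{ for } 0\le k<n\}.$$
A pair $(x,n)$ with $n\ge0$ stands for an orbit segment. For a collection $\cD$ of segments put $\cD_n=\{x:(x,n)\in\cD\}$. Let $\Lambda_n(\cD,\rho)$ be the supremum of $\sum_{x\in E}e^{S_n\phi(x)}$ over the $(n,\rho)$-separated sets $E\subset\cD_n$, and let
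$$P(\cD)=\lim_{\rho\to0}\limsup_{n\to\infty}\frac1n\log\Lambda_n(\cD,\rho).$$
For the collection of all segments this is the topological pressure $P$ of $\phi$. An \emph{equilibrium state} is an invariant probability $\nu$ with $h_\nu(f)+\int\phi\,d\nu=P$. For $\phi=0$ it is a maximal entropy measure.

We assume that there are collections $\cP,\cG,\cS$ such that every $(x,n)$ has a \emph{decomposition} $n=p+m+s$ with
$$(x,p)\in\cP,\qquad (f^px,m)\in\cG,\qquad (f^{p+m}x,s)\in\cS .$$
Segments of length zero belong to all three collections. We also assume that the following hold for some $\delta,C_0>0$, $\theta\in(0,1)$ and integers $\tau,n_0\ge1$.
\begin{itemize}
\item[(H1)] \emph{Specification.} Let $(x_i,n_i)\in\cG$ with $n_i\ge n_0$, for $1\le i\le k$. If $t_1=0$ and $t_{i+1}\ge t_i+n_i+\tau$, there is $y$ with $f^{t_i}y\in B_{n_i}(x_i,\delta)$ for every $i$.
\item[(H2)] \emph{Hyperbolicity.} If $(x,n)\in\cG$ and $y\in B_n(x,\delta)$, then
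$$d(f^kx,f^ky)\le C_0\theta^{\min(k,n-k)}\quad\text{for }0\le k<n.$$
\item[(H3)] \emph{Pressure gap.} The collection $\cC=\cP\cup\cS$ satisfies $P(\cC)<P$.
\end{itemize}
Condition (H2) is the usual way of checking the Bowen property for H\"older potentials. Only the single scale $\delta$ occurs in (H1) and (H2).

\begin{remark}\label{r.gap}
Suppose that specification is known only with one fixed gap $\tau_0$, and that $\cG$ contains segments of every large length. Then (H1) holds, since a longer gap can be filled with one more good segment.
\end{remark}

\noindent{\bf Second Setting.}
Let $\cA$ be a finite alphabet. Let $\omega\ge0$ be a function on the nonempty words, with $\omega(w)\le1$ whenever $|w|\ge2$. The \emph{weight} of a word is
$$W(w)=\prod_I\omega(w_I),$$
where $I$ runs over the nonempty intervals of positions of $w$. The empty word has weight $1$. Then $W(uv)\le W(u)W(v)$. For a set of words put $W(E)=\sum_{w\in E}W(w)$. Let $\cL=\{w:W(w)>0\}$ and $Z_n=W(\cA^n)$. We assume that $P_W=\lim\frac1n\log Z_n>-\infty$.

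Fix a set $\cB\subset\cL$ of \emph{bad} words. A word $w\in\cL$ is \emph{$M$-regular} if
$$|z|<\max\{M,\min(|u|,|v|)\}\quad\text{whenever } w=uzv \text{ with } z\in\cB.$$
We assume that the following hold for some $C,c>0$ and integers $K,\tau\ge1$.
\begin{itemize}
\item[(W1)] $W(\cB\cap\cA^n)\le Ce^{n(P_W-c)}$ for all $n$.
\item[(W2)] If $a,a'\in\cA$, $awa'\in\cL$ and $w\notin\cB$, then $\omega(awa')\ge1-Ce^{-c|w|}$.
\item[(W3)] For $M\ge1$, let $w^\circ$ denote $w$ with $KM$ letters deleted at each end. If $w_1,\dots,w_k$ are $M$-regular and longer than $2KM$, there are words $\xi_i$ of length $2KM+\tau$ such that
$$W(w_1^\circ\xi_1w_2^\circ\cdots\xi_{k-1}w_k^\circ)\ge e^{-CMk}\prod_{i}W(w_i).$$
\end{itemize}

Let $\sigma$ be the shift on $\cA^\Z$, and let $[w]=\{x:x_{[0,|w|)}=w\}$. A function on $\cA^\Z$ is \emph{local} if it depends on finitely many coordinates. We write $\|\cdot\|$ for the total variation norm of a signed measure. For an invariant probability $\mu$, put
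$$\beta(n)=\big\|\law(x_{<0},x_{\ge n})-\law(x_{<0})\otimes\law(x_{\ge n})\big\|.$$

\subsection{Statement of the main results}

Theorems \ref{thA}--\ref{thC} concern the First Setting.

\begin{maintheorem}[Uniqueness and Bernoulli property]\label{thA}
The potential $\phi$ has a unique equilibrium state $\nu$, and the natural extension of $(f,\nu)$ is Bernoulli.
\end{maintheorem}

The uniqueness statement is a variant of the theorem of \cite{CT16}. We include a proof because our hypotheses are slightly different.

\begin{maintheorem}[Exponential decay of correlations]\label{thB}
For every $\alpha'\in(0,1]$ there are $C,c>0$ such that, for all $\alpha'$-H\"older functions $\Phi,\Psi$ and all $n\ge0$,
$$\Big|\int\Phi\cdot(\Psi\circ f^n)\,d\nu-\int\Phi\,d\nu\int\Psi\,d\nu\Big|\le C\|\Phi\|_{C^{\alpha'}}\|\Psi\|_{C^{\alpha'}}e^{-cn}.$$
\end{maintheorem}

\begin{maintheorem}[Central limit theorem]\label{thC}
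Let $\Phi$ be H\"older with $\int\Phi\,d\nu=0$, and put
$$\varsigma^2=\int\Phi^2d\nu+2\sum_{k\ge1}\int\Phi\cdot(\Phi\circ f^k)\,d\nu.$$
Then $S_n\Phi/\sqrt n$ converges in law to the centered normal distribution of variance $\varsigma^2$. Moreover, $\varsigma=0$ if and only if $\Phi=\Psi\circ f-\Psi$ for some $\Psi\in L^2(\nu)$.
\end{maintheorem}

\begin{corollary}\label{c.bowen}
Let $f$ be an expansive homeomorphism with specification, that is, for each $\delta>0$ the collection of all segments satisfies (H1). Then its maximal entropy measure is Bernoulli. There is a metric, compatible with the topology, for which Theorems \ref{thA}--\ref{thC} hold for every H\"older potential.
\end{corollary}

\begin{corollary}\label{c.DA}
Theorems \ref{thA}--\ref{thC} hold for the $C^1$-open sets of Ma\~n\'e and Bonatti--Viana diffeomorphisms, and the H\"older potentials, for which uniqueness is proved in \cite{CFT19} and \cite{CFT18}.
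\end{corollary}

All of this follows from a result in the Second Setting.

\begin{maintheorem}\label{thD}
Assume (W1)--(W3). There is a $\sigma$-invariant probability $\mu$ on $\cA^\Z$ with the following properties.
\begin{enumerate}
\item $\mu[w]\le Ce^{-|w|P_W}W(w)$ for every word $w$.
\item Let $F$ be local and $\eta>0$. The words $w\in\cA^n$ such that $|S_nF(x)-n\int F\,d\mu|>\eta n$ for some $x\in[w]$ have total weight at most $Ce^{n(P_W-c)}$, where $C,c>0$ depend on $F$ and $\eta$.
\item $\beta(n)\le Ce^{-cn}$ for some $C,c>0$.
\end{enumerate}
\end{maintheorem}

\subsection{Some examples}

\begin{example}
Let $X$ be a subshift whose language decomposes as $\cC^p\cG\cC^s$ in the sense of \cite{CT12}. Suppose that words of $\cG$ can be joined with any prescribed gaps of length at least $\tau$, and that $\cC^p\cup\cC^s$ has smaller pressure than $X$ for a H\"older potential $\phi$. With the metric $2^{-\min\{|k|:x_k\ne y_k\}}$ and $\delta=1/2$, the sets $B_n(x,\delta)$ are cylinders, and (H1)--(H3) hold. So Theorems \ref{thA}--\ref{thC} hold without the overlap condition of \cite{Cli18}.
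\end{example}

\begin{example}
The Bowen property cannot replace (H2) and H\"older continuity. On $\{-1,1\}^\Z$ the potential $\sum_{k\ge1}k^{-3}x_0x_k$ has the Bowen property. Its equilibrium state is a ferromagnetic Ising measure with $\int x_0\,d\nu=0$, and Griffiths' inequality gives $\int x_0x_n\,d\nu\ge\tanh(n^{-3})$.
\end{example}

\begin{example}
An irreducible subshift of finite type with period two has specification with bounded gaps, and its maximal entropy measure is not mixing. This is why the gaps in (H1) are prescribed. We do not treat the periodic case, nor flows. Our rates come from a Baire argument and are not explicit.
\end{example}

\section{Construction of the Measure}\label{s.measure}

Sections \ref{s.measure}--\ref{s.coupling} take place in the Second Setting. Multiplying $\omega$ on single letters by $e^{-P_W}$, we assume that $P_W=0$. The letters $C,c$ denote positive constants that may change from line to line. They do not depend on $M$ unless $M$ has been fixed.

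\begin{lemma}\label{l.count}
There is $C_1$ such that $1\le Z_n\le C_1$ for all $n$. The words of length $n$ that are not $M$-regular have total weight at most $Ce^{-cM}$.
\end{lemma}

\begin{proof}
Submultiplicativity gives $Z_n\ge1$. Put $Y_n=\max_{m\le n}Z_m$. A word of $\cL$ that is not $M$-regular has the form $uzv$ with $z\in\cB$, $|z|\ge M$ and $\min(|u|,|v|)\le|z|$. Since $Z_k$ grows subexponentially, (W1) bounds the weight of such words of length $n$ by
\begin{equation}\label{e.irr}
2Y_n\sum_{m\ge M}\sum_{k\le m}Z_k\,W(\cB\cap\cA^m)\le Ce^{-cM}Y_n .
\end{equation}
Fix $M_0$ with $Ce^{-cM_0}\le1/2$. Let $R_m$ be the weight of the $M_0$-regular words of length $m>2KM_0$. Glue $k$ of them by (W3). The result determines them up to $|\cA|^{2KM_0k}$ choices, so $R_m^k\le C^kZ_{\ell}$ for some $\ell\le k(m+\tau)$. Taking $k$-th roots and letting $k\to\infty$ gives $R_m\le C$. Hence $Z_m\le C+Y_n/2$ for all $m\le n$, and $Y_n\le2C$. The second claim now follows from \eqref{e.irr}.
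\end{proof}

Fix $M_1$ such that, for $M\ge M_1$, the $M$-regular words of each length have weight at least $1/2$.

A \emph{past} is a left-infinite sequence and a \emph{future} is a right-infinite one. Let $u$ be a word or a past, $v$ a word or a future, and $w$ a possibly empty word. Define $\Gamma_w(u,v)$ as the product of $\omega$ over the subwords of $uwv$ that lie neither in $u$ nor in $v$. For finite words,
$$W(uwv)=W(u)\,\Gamma_w(u,v)\,W(v).$$
We have $\Gamma_w\le W(w)$, and $\Gamma_w(u,v)$ can only decrease when $u$ is extended to the left or $v$ to the right. In particular, $\Gamma_w$ is upper semicontinuous on pairs of a past and a future.

For a set $E$ of futures define
$$m^+(E)=\lim_{N\to\infty}\inf\Big\{\sum_iW(v_i):\ E\subset\bigcup_i[v_i],\ |v_i|\ge N\Big\}.$$
This is a metric outer measure, so it gives a Borel measure. Covering $[v]$ by its extensions shows that $m^+[v]\le C_1W(v)$. Define $m^-$ on pasts in the same way.

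\begin{lemma}\label{l.conf}
For every word $w$ and Borel set $E$ of futures,
$$m^+(wE)=\int_E\Gamma_w(\varnothing,v)\,dm^+(v).$$
The symmetric formula holds for $m^-$.
\end{lemma}

\begin{proof}
Covers of $E$ correspond to covers of $wE$, and $W(wv)=\Gamma_w(\varnothing,v)W(v)$. If $E\subset[v_0]$, this gives $m^+(wE)\le\Gamma_w(\varnothing,v_0)m^+(E)$. Split $E$ into cylinders of length $n$ and let $n\to\infty$ to obtain the upper bound.

If $\Gamma_w(\varnothing,\cdot)\ge t$ on $E$, then $\Gamma_w(\varnothing,v)\ge t$ for every cylinder $[v]$ meeting $E$. So $m^+(wE)\ge t\,m^+(E)$. Splitting $E$ according to the values of $\Gamma_w(\varnothing,\cdot)$ gives the lower bound.
\end{proof}

Write $x\in\cA^\Z$ as $(u,v)=(x_{<0},x_{\ge0})$ and define
$$d\tilde\mu=\Gamma_\varnothing(u,v)\,dm^-(u)\,dm^+(v).$$
On the cylinder $[w]$ write $x=uwv$. By Lemma \ref{l.conf},
\begin{equation}\label{e.prod}
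d\tilde\mu=\Gamma_w(u,v)\,dm^-(u)\,dm^+(v)\quad\text{on }[w].
\end{equation}
The same formula holds when $w$ occupies the positions $[-|w|,0)$. So $\tilde\mu$ is $\sigma$-invariant, and $\tilde\mu[w]\le C_1^2W(w)$.

\begin{lemma}\label{l.lower}
Let $M\ge M_1$, and let $w_1,\dots,w_k$ be $M$-regular and longer than $2KM$. Consider the sequences that show $w_1^\circ,\dots,w_k^\circ$ in this order, starting at position $0$ and separated by gaps of length $2KM+\tau$. They form a set of $\tilde\mu$-measure at least $e^{-CMk}\prod_iW(w_i)$.
\end{lemma}

\begin{proof}
We first show that, for every word $w$,
\begin{equation}\label{e.frost}
\limsup_{n\to\infty}\sum_{|u|=|v|=n}W(uwv)\le C_1^2\,\tilde\mu[w].
\end{equation}
Let $\lambda_n^+$ put mass $W(v)$ at one point of each cylinder $[v]$ of length $n$. Define $\lambda_n^-$ likewise. Pass to a subsequence that realizes the upper limit and along which $\lambda_n^\pm$ converge weakly to $\lambda^\pm$. Then $\lambda^+[v]\le C_1W(v)$ for every $v$. By the definition of $m^+$, this gives $\lambda^+\le C_1m^+$. Similarly $\lambda^-\le C_1m^-$.

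Let $\Gamma_w^r$ be $\Gamma_w$ evaluated on the last $r$ letters of $u$ and the first $r$ letters of $v$. It is continuous and decreases to $\Gamma_w$. So the left side of \eqref{e.frost} is at most $C_1^2\iint\Gamma_w^r\,dm^-dm^+$. Let $r\to\infty$ and use \eqref{e.prod}.

Now apply (W3) to $u,w_1,\dots,w_k,v$, where $u,v$ run over the $M$-regular words of length $n$. The glued word determines $(u,v)$ up to $|\cA|^{4KM}$ choices. So the glued words have total weight at least $e^{-CMk}\prod_iW(w_i)$. Each has the form $u'wv'$, where $|u'|=|v'|=n+\tau$ and $w=w_1^\circ\xi_1\cdots\xi_{k-1}w_k^\circ$. Sum \eqref{e.frost} over these finitely many $w$.
\end{proof}

In particular $\tilde\mu\ne0$. Let $\mu$ be its normalization. This proves item (1) of Theorem \ref{thD}. For a set $E$ of words of equal length, write $\mu[E]=\sum_{w\in E}\mu[w]$.

We record two inequalities. Let $I_1,\dots,I_k$ be disjoint intervals and $E_1,\dots,E_k$ sets of words. Submultiplicativity and Lemma \ref{l.count} give
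\begin{equation}\label{e.U}
\mu\{x:x_{I_i}\in E_i\text{ for all }i\}\le C^k\prod_iW(E_i).
\end{equation}
For $E\subset\cA^m$ and $M\ge M_1$, Lemmas \ref{l.count} and \ref{l.lower} give
\begin{equation}\label{e.L}
W\{w\in\cA^{m+2KM}:w^\circ\in E\}\le e^{CM}\mu[E]+Ce^{-cM}.
\end{equation}

\begin{lemma}\label{l.wm}
The measure $\mu$ is weakly mixing.
\end{lemma}

\begin{proof}
Let $E,E'$ be unions of cylinders of length $m$, and let $M\ge M_1$. The $M$-regular words $w$ with $[w^\circ]\subset E$ and $|w^\circ|=m$ have weight at least $c(\mu(E)-Ce^{-cM})$. Apply Lemma \ref{l.lower} with $k=3$. Sum over such words for $E$ and for $E'$, and over all $M$-regular middle words of a given length. We obtain $\kappa_M>0$, independent of $E,E'$, such that
$$\liminf_{n\to\infty}\mu(E\cap\sigma^{-n}E')\ge\kappa_M\big(\mu(E)-Ce^{-cM}\big)_+\big(\mu(E')-Ce^{-cM}\big)_+.$$
By approximation this holds for all Borel sets. Taking $M$ large, the lower limit is positive whenever $E$ and $E'$ have positive measure. So $\mu$ is ergodic. An eigenfunction with eigenvalue different from $1$ would give a set $E$ of positive measure that is disjoint from $\sigma^{-n}E$ for infinitely many $n$. Hence there is none.
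\end{proof}

\section{Large Deviations}\label{s.ld}

We say that a sequence of events is \emph{exponentially unlikely} if their probabilities are at most $Ce^{-cn}$. The next lemma contains item (2) of Theorem \ref{thD}.

\begin{lemma}\label{l.avg}
Let $F$ be local, $q\ge1$ and $\eta>0$. Consider the words $w\in\cA^{qn}$ such that
$$\Big|\frac1n\sum_{i<n}F(\sigma^{qi}x)-\int F\,d\mu\Big|>\eta\quad\text{for some }x\in[w].$$
Their total weight is at most $Ce^{-cn}$. In particular such a deviation is exponentially unlikely.
\end{lemma}

\begin{proof}
Consider blocks $w$ of length $m+2KM$, a multiple of $q$. Average $F\circ\sigma^t$ over the multiples $t$ of $q$ for which it is determined by $w^\circ$. Call $w$ atypical if this average differs from $\int F\,d\mu$ by more than $\eta/2$.

By Lemma \ref{l.wm}, $\sigma^q$ is ergodic. So, for fixed $M$, the probability of an atypical block tends to $0$ as $m\to\infty$. Given $\eps>0$, choose first $M$ and then $m$ large. By \eqref{e.L}, the atypical blocks have weight less than $\eps$. Also, the omitted times $t$ form a negligible fraction of the block.

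Cut a long word as in the statement into $k$ blocks and a remainder. At least $\eta'k$ blocks are atypical, where $\eta'>0$ depends only on $\eta$ and $\sup|F|$. The total weight is thus at most $C_1(2C_1)^k\eps^{\eta'k}$. This decays exponentially if $\eps$ is small.
\end{proof}

A set $\cR$ of words is \emph{rare} if $\mu[\cR\cap\cA^m]\le Ce^{-cm}$ for all $m$.

\begin{lemma}\label{l.cover}
Let $\cR$ be rare and $\eta>0$. For all large $L$, it is exponentially unlikely that more than $\eta n$ points of $[0,n)$ lie in intervals $I$ with $|I|\ge L$ and $x_I\in\cR$.
\end{lemma}

\begin{proof}
Apply \eqref{e.L} with $M=\lceil\eps m\rceil$ and $\eps$ small, and use $Z_k\le C_1$. It follows that the words of length $3m$ whose middle third is in $\cR$ have weight at most $Ce^{-c_1m}$, for some $c_1>0$.

The probability that some $I$ as in the statement meets $[0,n)$ and has length at least $n$ is at most $\sum_{m\ge n}(n+m)Ce^{-cm}$. Discard this event. Replace each remaining $I$ that meets $[0,n)$ by the concentric interval of triple length, which lies in $[-2n,3n)$.

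A minimal subcover of a finite union of intervals splits into two disjoint families. So there are disjoint tripled intervals, of lengths $3m_i$ with $m_i\ge L$, such that $\sum m_i\ge\eta n/6$. By \eqref{e.U}, the probability that such a family exists is at most
$$e^{-c_1\eta n/12}\sum_{\text{families}}\ \prod_iCe^{-c_1m_i/2}\le e^{-c_1\eta n/12}\Big(1+\sum_{m\ge L}Ce^{-c_1m/2}\Big)^{5n}.$$
For large $L$ this decays exponentially.
\end{proof}

A bounded measurable function $G\ge0$ is \emph{$\eta$-small} if the events $\{S_nG>\eta n\}$ are exponentially unlikely. In that case $\int G\,d\mu\le\eta$. A bounded measurable function $F$ is \emph{steady} if, for every $\eta>0$, there is a local $\tilde F$ such that $|F-\tilde F|$ is $\eta$-small. Steadiness is preserved by shifts, linear combinations and absolute values. We identify a set of pasts with the set of sequences having those pasts.

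\begin{lemma}\label{l.tame}
Let $H$ be a closed set of pasts. Let $H_m$ be the set of pasts that share their last $m$ letters with an element of $H$. If $\mu(H_m\setminus H)\le Ce^{-cm}$ for all $m$, then $\one_H$ is steady.
\end{lemma}

\begin{proof}
The set $H_m\setminus H_{m+1}$ is described by a set of words of length $m+1$. Together, these words form a rare set. If $\sigma^tx\in H_L\setminus H$, then one of them, of length greater than $L$, ends at position $t-1$. By Lemma \ref{l.cover}, $\one_{H_L}-\one_H$ is $\eta$-small for large $L$.
\end{proof}

Let $\mathsf p_t$ be the conditional law of $x_t$ given $x_{<t}$. Let $\mathsf q_t$ be its conditional law given $x_{[t-L,t)}$, defined arbitrarily on words of measure zero. Put $e_L=\|\mathsf p_0-\mathsf q_0\|$.

\begin{lemma}\label{l.hell}
For every $\eta>0$, the function $e_L$ is $\eta$-small for all large $L$.
\end{lemma}

\begin{proof}
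Let $\chi_L(x)=\sum_{b=1}^L\log\omega(x_{[0,b)})$ and $h_L=H_\mu(x_0\mid x_{[-L,0)})$. Both are nonincreasing in $L$. By Jensen's inequality,
$$\sum_{L=1}^n\Big(h_{L-1}+\int\chi_L\,d\mu\Big)=H_\mu(x_{[0,n)})+\int\log W(x_{[0,n)})\,d\mu\le\log C_1 .$$
So, given $\eps>0$, we have $h_L+\int\chi_L\,d\mu\le\eps$ for all large $L$. Fix such an $L$. The function $\chi_L-\log\mathsf q_0(x_0)$ agrees almost everywhere with a bounded local function, and its integral is at most $\eps$.

The law of the past has the density $D(u)=\int\Gamma_\varnothing(u,v)\,dm^+(v)/\tilde\mu(\cA^\Z)$ with respect to $m^-$. Therefore $\mu(D<e^{-\eps n})\le C_1e^{-\eps n}$. Also, almost surely,
$$\prod_{t<n}\mathsf p_t(x_t)\le\frac{C\,W(x_{[0,n)})}{D(x_{<0})},\qquad \log W(x_{[0,n)})\le S_n\chi_L(x)+O(1).$$
With Lemma \ref{l.avg}, we see that outside an exponentially unlikely event
\begin{equation}\label{e.lr}
\sum_{t<n}\log\frac{\mathsf p_t(x_t)}{\mathsf q_t(x_t)}\le3\eps n+O(1).
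\end{equation}

The Hellinger affinity $r_t=\sum_a\sqrt{\mathsf p_t(a)\mathsf q_t(a)}$ is almost surely positive, and $r_t\le\exp(-e_L(\sigma^tx)^2/8)$. The product $\prod_{t<n}r_t^{-1}\sqrt{\mathsf q_t(x_t)/\mathsf p_t(x_t)}$ is a martingale of mean one. So it exceeds $e^{\eps n}$ with probability at most $e^{-\eps n}$. Together with \eqref{e.lr}, this gives $S_n(e_L^2)\le24\eps n$ for large $n$, outside an exponentially unlikely event. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proposition}\label{p.steady}
If $F$ is steady and depends only on $x_{<j}$ for some $j$, then $\E(F\mid x_{<0})$ is steady. The same holds with time reversed.
\end{proposition}

\begin{proof}
First let $G\ge0$ be $\eta$-small and depend only on $x_{<j}$, with $j\ge1$. Along each residue class of $t$ modulo $j$, the variables $G\circ\sigma^t-\E(G\circ\sigma^t\mid x_{<t})$ are bounded martingale differences. By Azuma's inequality, $\E(G\mid x_{<0})$ is $2\eta$-small.

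Now choose a local $\tilde F$ such that $|F-\tilde F|$ is $\eta$-small. Increase $j$ so that $\tilde F$ depends only on $x_{[-j,j)}$. For $L\ge j$, let $F_L$ be the expectation of $\tilde F$ when $x_{<0}$ is given and the letters $x_0,\dots,x_{j-1}$ are generated successively by the laws $\mathsf q_t$. Then $F_L$ is local. Replacing the transition laws one at a time gives
$$\big|\E(F\mid x_{<0})-F_L\big|\le\E\Big(|F-\tilde F|+\sup|\tilde F|\sum_{i<j}e_L\circ\sigma^i\ \Big|\ x_{<0}\Big).$$
By Lemma \ref{l.hell} and the first paragraph, the right side is $4\eta$-small for large $L$. Our hypotheses and the construction of $\mu$ are symmetric under time reversal, which gives the last claim.
\end{proof}

\section{Synchronization}\label{s.sync}

\begin{lemma}\label{l.rect}
There are a word $\xi$ and steady functions $\zeta^-,\zeta^+$ with values in $[0,1]$, depending only on $x_{<0}$ and only on $x_{\ge0}$ respectively, such that:
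\begin{enumerate}
\item $\Gamma_\xi(u,v)>0$ whenever $\zeta^-(u)>0$ and $\zeta^+(v)>0$;
\item $\int\zeta^-\cdot\one_{[\xi]}\cdot(\zeta^+\circ\sigma^{|\xi|})\,d\mu>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Regular pasts and futures.} Let $R^-$ be the closed set of pasts with the following two properties. All subwords are in $\cL$. Every bad subword is shorter than the larger of $M$ and the number of letters to its right. Define $R^+$ symmetrically. By (W1) and \eqref{e.U}, $\mu(R^\pm)\ge1-Ce^{-cM}$. Fix $M$ so that these numbers are positive, and put $j=KM$.

In the notation of Lemma \ref{l.tame}, almost every past in $R^-_m\setminus R^-$ has a bad subword of some length $\ell>m/2$ with at most $\ell$ letters to its right. Hence
\begin{equation}\label{e.hull}
\mu(R^-_m\setminus R^-)\le Ce^{-cm}.
\end{equation}
If $x_{<0}\in R^-$ and $x_{\ge-n}\in R^+$, then $x_{[-n,0)}$ is $M$-regular. By ergodicity, almost every past in $R^-$ therefore has arbitrarily long $M$-regular suffixes. The symmetric statement holds for $R^+$.

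Let $H^-$ be the support of the law of the past restricted to $R^-$. Define $H^+$ likewise.

\emph{Gluing.} We claim that $W(w)\ge\kappa_1W(w^\circ)$ for all $M$-regular $w$ longer than $2j$, with a constant $\kappa_1>0$. Indeed, at most $2j$ subwords of each length are not contained in $w^\circ$. If such a subword is long, then regularity shows that it is not bad after its first and last letters are removed. So (W2) applies to it. The short ones contribute boundedly many factors from a finite set of positive numbers. This proves the claim.

By (W3), there is thus $\kappa>0$ with the following property. For all long $M$-regular words $u,v$, some $\xi$ of length $2j+\tau$ satisfies
\begin{equation}\label{e.kappa}
\Gamma_\xi(u^\circ,v^\circ)\ge\kappa .
\end{equation}
For a past $u$, let $u^\circ$ be $u$ without its last $j$ letters. For a future $v$, let $v^\circ$ be $v$ without its first $j$ letters. There are finitely many $\xi$. Passing to the limit, for almost every $u\in R^-$ and almost every $v\in R^+$ some $\xi$ satisfies \eqref{e.kappa}.

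For each $\xi$, inequality \eqref{e.kappa} defines a closed set of pairs. These finitely many closed sets cover $H^-\times H^+$, so one of them has nonempty interior in it. We obtain $\xi$ and nonempty sets $J^\pm$, each the intersection of $H^\pm$ with a cylinder of length at least $j$, such that \eqref{e.kappa} holds on $J^-\times J^+$. By the definition of support, $\mu(J^\pm)>0$. By \eqref{e.hull}, Lemma \ref{l.tame} and its time reversal, the functions $\one_{J^\pm}$ are steady.

\emph{Removing the trimmed letters.} All elements of $J^-$ end with the same word $u_0$ of length $j$. Put
$$\zeta^-=\E(\one_{J^-}\circ\sigma^j\mid x_{<0})=\one_{J^-}(x_{<0}u_0)\cdot\mu(x_{[0,j)}=u_0\mid x_{<0}).$$
Define $\zeta^+$ symmetrically. These functions are steady by Proposition \ref{p.steady}. If $\zeta^-(u)>0$, then $u=(uu_0)^\circ$ with $uu_0\in J^-$, and similarly for $\zeta^+$. So $\Gamma_\xi(u,v)\ge\kappa$ whenever $\zeta^-(u)\zeta^+(v)>0$. This proves (1).

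By \eqref{e.prod}, the integral in (2) is at least $c\kappa\int\zeta^-dm^-\int\zeta^+dm^+$. This is positive, because $\int\zeta^\pm d\mu=\mu(J^\pm)>0$ and the laws of the past and the future are absolutely continuous with respect to $m^\mp$ and $m^\pm$ in the obvious order, that is, the past with respect to $m^-$ and the future with respect to $m^+$.
\end{proof}

Fix $n$. Let $x$ and $y$ both have law $\mu$, agree on $[0,n)$, and be conditionally independent given their common word $w$ on that interval. Let $z=x_{<n}\,y_{\ge n}$ be the sequence with the past of $x$ and the future of $y$.

\begin{lemma}\label{l.splice}
It is exponentially unlikely that $z$ has a subword outside $\cL$.
\end{lemma}

\begin{proof}
Let $5\eta$ be half of the integral in Lemma \ref{l.rect}(2). Choose local functions $\tilde\zeta^\pm$ with values in $[0,1]$ such that $|\zeta^\pm-\tilde\zeta^\pm|$ are $\eta$-small. The local function $\tilde F=\tilde\zeta^-\one_{[\xi]}(\tilde\zeta^+\circ\sigma^{|\xi|})$ has integral at least $8\eta$. By Lemma \ref{l.avg}, $S_n\tilde F(x)\ge7\eta n$ outside an exponentially unlikely event.

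For all but boundedly many $t\in[0,n)$, the interval $[t,t+|\xi|)$ lies in $[0,n)$ and $\tilde\zeta^+(\sigma^{t+|\xi|}x)=\tilde\zeta^+(\sigma^{t+|\xi|}y)$. Now use the smallness of $|\zeta^--\tilde\zeta^-|$ along $x$ and that of $|\zeta^+-\tilde\zeta^+|$ along $y$. Outside an exponentially unlikely event,
$$\sum_{0\le t\le n-|\xi|}\zeta^-(\sigma^tx)\,\one_{[\xi]}(\sigma^tx)\,\zeta^+(\sigma^{t+|\xi|}y)\ge5\eta n-O(1).$$
For large $n$ some term is positive. For that $t$ we have $z=x_{<t}\,\xi\,y_{\ge t+|\xi|}$. By Lemma \ref{l.rect}(1), $\omega$ is positive on every subword of $z$ that meets this occurrence of $\xi$. The other subwords belong to $x$ or to $y$, and $\omega$ is almost surely positive on them.
\end{proof}

\begin{proposition}[Approximate Markov property]\label{p.markov}
We have $\|\law(z)-\mu\|\le Ce^{-cn}$. In particular, $\int e_n\,d\mu\le Ce^{-cn}$.
\end{proposition}

\begin{proof}
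Let $\Theta(x)=\prod_{I\supset[-1,n]}\omega(x_I)\le1$. For $x=uwv$ with $w\in\cL$,
$$\Gamma_w(u,v)=W(w)^{-1}\,\Gamma_w(u,\varnothing)\,\Gamma_w(\varnothing,v)\,\Theta(x).$$
Let $z'=y_{<n}\,x_{\ge n}$. By \eqref{e.prod}, the law of $(x,y)$ multiplied by $\Theta(z)\Theta(z')$ is invariant under the exchange of futures $(x,y)\mapsto(z,z')$. Hence
$$\|\law(z)-\mu\|\le2\,\E\big(1-\Theta(z)\Theta(z')\big)\le4\,\E\big(1-\Theta(z)\big).$$

Fix a small $\eps>0$. The event $\mu[w]<e^{-\eps n}W(w)$ has probability at most $C_1e^{-\eps n}$. By this and Lemma \ref{l.splice}, it suffices to estimate $\E(1-\Theta(z))$ on the event that $\mu[w]\ge e^{-\eps n}W(w)$ and all subwords of $z$ are in $\cL$.

Order the intervals containing $[-1,n]$ by length and telescope the product. This gives
$$1-\Theta(z)\le\sum_{I\supset[-1,n]}\big(1-\omega(z_I)\big)\prod_{[-1,n]\subset I'\subsetneq I}\omega(z_{I'}).$$
Fix $I$, and write a possible value of $z_I$ as $uwv$. Its probability is
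$$\frac{\mu[uw]\,\mu[wv]}{\mu[w]}\le Ce^{\eps n}\,\frac{W(uw)\,W(wv)}{W(w)}.$$
Multiplying the last fraction by the product over $I'$ gives $W^\flat(uwv)$, where $W^\flat$ denotes the product of $\omega$ over all proper subwords.

For letters $a,a'$ we have $W^\flat(aw'a')\le\omega(a)W(w')\omega(a')$. Use (W1) when $w'$ is bad, and (W2) with Lemma \ref{l.count} when it is not. We get
$$\sum_{w''\in\cL\cap\cA^m}W^\flat(w'')\big(1-\omega(w'')\big)\le Ce^{-c_2m},$$
with $c_2>0$ independent of $\eps$. At most $m$ intervals of length $m$ contain $[-1,n]$. So the expectation is at most $Ce^{\eps n}\sum_{m>n}me^{-c_2m}$. Take $\eps=c_2/2$.

Finally, $\int e_n\,d\mu$ is the norm of the difference between the laws of $x_{\le n}$ and $z_{\le n}$.
\end{proof}

\section{Exponential Mixing in the Second Setting}\label{s.coupling}

We now prove item (3) of Theorem \ref{thD}.

\begin{lemma}\label{l.beta}
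We have $\beta(n)\to0$.
\end{lemma}

\begin{proof}
Let $D>\ell$, $w_1=x_{[0,\ell)}$ and $w_2=x_{[D,D+\ell)}$. Apply Proposition \ref{p.markov} twice. Up to an error $Ce^{-c\ell}$, the joint law of $x_{<0}$ and $x_{\ge D+\ell}$ is obtained by drawing $(w_1,w_2)$, then $x_{<0}$ given $w_1$ alone, and $x_{\ge D+\ell}$ given $w_2$ alone. Hence
$$\beta(D+\ell)\le Ce^{-c\ell}+\|\law(w_1,w_2)-\law(w_1)\otimes\law(w_2)\|.$$
By weak mixing, the last term is arbitrarily small for suitable $D$. Since $\beta$ is nonincreasing, the lemma follows.
\end{proof}

Fix $c_3>0$ such that $\int e_m\,d\mu\le Ce^{-4c_3m}$. Call a word $aw$, with $a\in\cA$, \emph{unstable} if the conditional laws of the next letter given $aw$ and given $w$ differ in norm by more than $e^{-2c_3|w|}$. By Markov's inequality, the unstable words form a rare set. By martingale convergence, almost surely,
\begin{equation}\label{e.stable}
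\text{if no suffix of $x_{<t}$ longer than $\ell$ is unstable, then }e_\ell(\sigma^tx)\le Ce^{-2c_3\ell}.
\end{equation}

Let $L$ be a large integer, to be fixed below. Put
$$\Delta(x)=\big\|\law(x_{[L,2L)}\mid x_{<0})-\law(x_{[L,2L)})\big\|.$$
This function is steady by Proposition \ref{p.steady}. By Lemma \ref{l.beta}, we may assume that $\int\Delta\,d\mu\le\beta(L)<1/8$.

\medskip
\noindent{\bf The coupling.}
Draw two independent pasts $x_{<0},y_{<0}$ from $\mu$. We extend them in stages. In each stage, given all that has been drawn, the new letters of each sequence follow the conditional law of $\mu$ given the past of that sequence. The first stage is a restart at time $0$.

At a \emph{restart} at time $s\in2L\Z$, draw the next $2L$ letters of both sequences so as to maximize the probability that they agree on $[s+L,s+2L)$. If they do not, the restart \emph{fails}, and we restart at $s+2L$. The conditional probability of failure is at most $\frac12(\Delta(\sigma^sx)+\Delta(\sigma^sy))$.

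If they agree, a \emph{run} begins at $s+L$. We then draw one letter at a time, always maximizing the probability of agreement. If the first disagreement occurs at time $t$, the run is $[s+L,t)$, and its length is $\ell=t-s-L\ge L$. We draw independently until the next multiple of $2L$, and restart there. The two restarts are at most $\ell+3L\le4\ell$ apart.

When a run has reached length $\ell$ at time $t$, the conditional probability that it ends at $t$ is at most
\begin{equation}\label{e.end}
\tfrac12\big(e_\ell(\sigma^tx)+e_\ell(\sigma^ty)\big).
\end{equation}

Both $x$ and $y$ have law $\mu$, and $y$ is independent of $x_{<0}$. So $\beta(n)$ is at most twice the probability that $x_{\ge n}\ne y_{\ge n}$.

Let $n$ be a multiple of $2L$, and suppose that no infinite run begins before $n$. Then at least one of the following holds:
\begin{itemize}
\item[(a)] at least $n/4L$ restarts in $[0,n)$ fail;
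\item[(b)] the finite runs beginning before $n$ have total length at least $n/8$.
\end{itemize}
We show that both events are exponentially unlikely.

\medskip
\noindent{\bf Failed restarts.}
Approximate $\Delta$ by a local function with an error that is $\frac1{100L}$-small, and apply Lemma \ref{l.avg} with $q=2L$. Outside an exponentially unlikely event, the sum of $\Delta(\sigma^sx)$ over the $n/2L$ multiples $s$ of $2L$ in $[0,n)$ is at most $n/8L$. The same holds for $y$. So the conditional probabilities of failure add up to at most $n/8L$. By Azuma's inequality, (a) is exponentially unlikely.

\medskip
\noindent{\bf Finite runs.}
By \eqref{e.end}, a run with a given beginning has length exactly $\ell$ with probability at most $\int e_\ell\,d\mu$. Sum over the beginnings before $n$ and over $\ell\ge n$. Outside an exponentially unlikely event, all the runs in (b) end before $2n$.

Say that a run of length $\ell$ ending at $t$ is of the first kind if $x_{<t}$ or $y_{<t}$ has an unstable suffix longer than $\ell$. Such a run is covered by an unstable subword of length greater than $L$. Runs are disjoint. By Lemma \ref{l.cover}, for large $L$ it is exponentially unlikely that the runs of the first kind inside $[0,2n)$ have total length at least $n/16$.

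Put $V_t=\ell$ if a run of length $\ell$ that is not of the first kind ends at $t$, and $V_t=0$ otherwise. If a run is in progress at time $t$, its current length and its kind are known before the letters at $t$ are drawn. By \eqref{e.stable} and \eqref{e.end}, the conditional expectation of $e^{c_3V_t}$ is at most $1+Ce^{-c_3L}$. Therefore
$$\operatorname{Prob}\Big(\sum_{t<2n}V_t\ge\frac n{16}\Big)\le e^{-c_3n/16}\big(1+Ce^{-c_3L}\big)^{2n}.$$
For large $L$ this decays exponentially. So (b) is exponentially unlikely.

Thus $\beta(n)\le Ce^{-cn}$ for multiples of $2L$, and by monotonicity for all $n$. This completes the proof of Theorem \ref{thD}. \qed

\section{Coding by a Partition of Unity}\label{s.coding}

We return to the First Setting. An ordinary partition could create entropy along its boundary. We avoid this by assigning a random letter to each point, in such a way that nearby points allow almost the same letters.

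Choose $\eta>0$ with $P(\cC)+4\eta<P$. Take a finite Lipschitz partition of unity $\{\vartheta_b\}$ such that each set $\{\vartheta_b>0\}$ has diameter at most $\delta$, and $\phi$ oscillates by less than $\eta$ on it. For a large integer $N$, let $\cA$ be the set of pairs $a=(b,i)$ with $1\le i\le N$. Put
$$\psi_a=\min\Big\{\frac1N,\ \Big(\vartheta_b-\frac{i-1}N\Big)_+\Big\},\qquad g_a=\psi_a\,e^{\phi}.$$
Then $\sum_a\psi_a=1$, and the functions $g_a$ are $\alpha$-H\"older.

The number of sets $\{\psi_a>0\}$ that meet a ball $B$ is at most $\sum_b(N\sup_B\vartheta_b+1)$. So we can fix $N$ and $\rho_0>0$ such that every closed ball of radius $\rho_0$ meets at most $e^\eta N$ of these sets, and $\phi$ oscillates by less than $\eta$ on it.

The \emph{cell} of a word $w=w_0\cdots w_{n-1}$ is
$$X(w)=\{x:\psi_{w_i}(f^ix)>0\text{ for }0\le i<n\}.$$
If $|w|=2r+1$ and $X(w)\neq\varnothing$, put
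$$Y(w)=f^rX(w),\qquad \gamma(w)=\sup_{Y(w)}g_{w_r}>0 .$$
Note that $Y(awa')\subset Y(w)$.

Define $\omega(w)=0$ if $X(w)$ is empty. For words with nonempty cells, put $\omega(a)=\gamma(a)$ on letters, $\omega(awa')=\gamma(awa')/\gamma(w)$ if $|w|$ is odd, and $\omega=1$ on words of even length. Then $\omega\le1$ on words of length at least two, and $\cL$ is the set of words with nonempty cells.

For $w\in\cL$, the weight $W(w)$ is the product, over the positions $i$, of $\gamma$ evaluated on the longest subword centered at $i$. In particular, for $|w|=n$ and $x\in X(w)$,
\begin{equation}\label{e.sand}
\prod_{i<n}g_{w_i}(f^ix)\le W(w)\le N^{-n}e^{S_n\phi(x)+\eta n}.
\end{equation}

\begin{lemma}\label{l.press}
For every $\rho>0$ there is $C_\rho$ such that, for every $\cD\subset\cG$,
$$\Lambda_n(\cD,\rho)\le C_\rho\,W\{w\in\cA^n:X(w)\cap\cD_n\ne\varnothing\}.$$
Moreover, $P\le P_W<\infty$.
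\end{lemma}

\begin{proof}
Let $E\subset\cD_n$ be $(n,\rho)$-separated. By (H2), two points of $E$ in the same cell can be $\rho$ apart only at times within a bounded distance of $0$ or $n$. So each cell contains at most $C_\rho$ points of $E$. Since
$$e^{S_n\phi(x)}=\sum_{w\in\cA^n}\prod_{i<n}g_{w_i}(f^ix),$$
the first claim follows from \eqref{e.sand}. In particular $P(\cG)\le P_W$.

Now let $E\subset X$ be $(n,2\rho)$-separated. Decompose each $(x,n)$ with $x\in E$. Approximate its three pieces by points of maximal $\rho$-separated subsets of $\cC_p$, $\cG_m$ and $\cC_s$. The resulting map is injective. Hence
\begin{equation}\label{e.split}
\sum_{x\in E}e^{S_n\phi(x)}\le e^{Cn\rho^\alpha}\sum_{p+m+s=n}\Lambda_p(\cC,\rho)\,\Lambda_m(\cG,\rho)\,\Lambda_s(\cC,\rho),
\end{equation}
with $\Lambda_0=1$. So $P\le\max\{P(\cC),P(\cG)\}$. By (H3), $P\le P(\cG)\le P_W$.
\end{proof}

Call $w$ a \emph{$\cC$-word} if $X(w)$ meets $\cC_{|w|}$. Declare $w\in\cL$ \emph{bad} if one of the following holds:
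\begin{itemize}
\item[(i)] some prefix or suffix of $w$, of length at least $|w|/5$, is a $\cC$-word;
\item[(ii)] $|w|=2r+1$ and $\gamma(w)\le\theta^{\alpha r/4}$.
\end{itemize}

\begin{lemma}\label{l.good}
If $w\in\cL\setminus\cB$ and $|w|=2r+1$, then $\diam Y(w)\le C\theta^{r/2}$. Moreover, for $y$ within distance $C_0\theta^{r}$ of $Y(w)$,
$$g_{w_r}(y)\ge\gamma(w)\big(1-C\theta^{\alpha r/4}\big).$$
\end{lemma}

\begin{proof}
Take $x\in X(w)$ and decompose $(x,2r+1)$. Since (i) fails, $p,s<(2r+1)/5$. Every point of $X(w)$ follows $x$ within $\delta$ for $2r+1$ steps. Applying (H2) to the middle piece gives the bound on the diameter. Hence $g_{w_r}(y)\ge\gamma(w)-C\theta^{\alpha r/2}$. Since (ii) fails, the second claim follows.
\end{proof}

\begin{proposition}\label{p.W}
Conditions (W1)--(W3) hold.
\end{proposition}

\begin{proof}
(W1). Let $E$ be a maximal $(n,\rho_0)$-separated subset of $\cC_n$. The cell of each $\cC$-word of length $n$ meets $B_n(x,\rho_0)$ for some $x\in E$. For a given $x$ there are at most $(e^\eta N)^n$ such words. By \eqref{e.sand}, each has weight at most $N^{-n}e^{S_n\phi(x)+2\eta n}$. So the $\cC$-words of length $n$ have weight at most
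$$e^{3\eta n}\Lambda_n(\cC,\rho_0)\le Ce^{n(P-\eta)}\le Ce^{n(P_W-\eta)}.$$
Submultiplicativity now gives (W1) for the words of type (i). A word $w=uav$ of type (ii), with $|u|=|v|=r$, satisfies $W(w)\le W(u)\gamma(w)W(v)$. So these words have weight at most $|\cA|\theta^{\alpha r/4}Z_r^2$, which also gives (W1).

(W2). For even lengths there is nothing to prove. For odd lengths, $Y(awa')$ is a nonempty subset of $Y(w)$, and Lemma \ref{l.good} applies.

(W3). Let $K\ge2$ be large. Given $M$-regular words $w_i$ longer than $2KM$, choose $x_i\in X(w_i)$ and decompose $(x_i,|w_i|)$. The prefix and suffix of this decomposition correspond to $\cC$-words, which are bad. So their lengths are less than $M$, and the middle piece is longer than $n_0$.

Place the words $w_i$ in order on the time axis, separated by gaps of length $\tau$. By (H1), one orbit $(y_t)$ follows all the middle pieces within $\delta$ at the corresponding times.

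Consider a position $l$ of $w_i^\circ$, placed at time $t$, with letter $a$. Let $D\ge KM$ be the number of letters of $w_i$ on the shorter side of it. Let $z$ be the subword centered at $l$ with radius $r=\lfloor D/2\rfloor$. Since $|z|\ge D\ge\max\{M,D-r\}$, regularity shows that $z$ is not bad. We have $f^lx_i\in Y(z)$, and (H2) gives
$$d(y_t,f^lx_i)\le C_0\theta^{D-M}\le C_0\theta^r .$$
By Lemma \ref{l.good}, $g_a(y_t)\ge\gamma(z)(1-C\theta^{\alpha D/8})$, with $C$ independent of $K$. Also, $\gamma(z)$ is at least the factor of $W(w_i)$ at position $l$.

Each value of $D$ occurs at most twice in $w_i$. So, for large $K$, the product of the numbers $1-C\theta^{\alpha D/8}$ over $w_i^\circ$ is at least $1/2$. The $2KM$ trimmed positions contribute at most $e^{CM}$ to $W(w_i)$. Hence the product of the numbers $g_a(y_t)$ over $w_i^\circ$ is at least $e^{-CM}W(w_i)$.

At each of the $2KM+\tau$ times $t$ between $w_i^\circ$ and $w_{i+1}^\circ$, choose a letter $a$ with $\psi_a(y_t)\ge1/|\cA|$. These letters form $\xi_i$. The first inequality in \eqref{e.sand}, applied to the orbit $(y_t)$, gives (W3).
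\end{proof}

\section{Existence and Uniqueness of the Equilibrium State}\label{s.unique}

Let $\mu$ be given by Theorem \ref{thD}. From now on, points of $\cA^\Z$ are denoted by $z$. By (W1),
\begin{equation}\label{e.badprob}
\mu\{z:z_{[-r,r]}\in\cB\}\le Ce^{-cr}.
\end{equation}
By the Borel--Cantelli lemma and Lemma \ref{l.good}, for almost every $z$ the closures of the sets $Y(z_{[-r,r]})$ decrease to a single point $\pi(z)$. Since
$$f\big(Y(z_{[-r-1,r+1]})\big)\subset Y\big((\sigma z)_{[-r,r]}\big),$$
we have $\pi\circ\sigma=f\circ\pi$. So $\nu=\pi_*\mu$ is $f$-invariant and ergodic.

\begin{proof}[Proof of Theorem \ref{thA}]
\emph{Existence.} By item (1) of Theorem \ref{thD} and the product formula for $W$, for every $r$,
$$h_\mu(\sigma)\ge P_W-\int\log\gamma(z_{[-r,r]})\,d\mu .$$
As $r\to\infty$, the numbers $\gamma(z_{[-r,r]})$ decrease to $g_{z_0}(\pi z)$. Hence
$$h_\mu(\sigma)\ge P_W-\int\phi\,d\nu-\int\log\psi_{z_0}(\pi z)\,d\mu,$$
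and the last integral is finite. On the other hand, $(\psi_a(x))_a$ is a probability vector for each $x$. Therefore
$$h_\mu(\sigma)\le h_\nu(f)+H_\mu(z_0\mid\pi)\le h_\nu(f)-\int\log\psi_{z_0}(\pi z)\,d\mu .$$
So $h_\nu(f)+\int\phi\,d\nu\ge P_W\ge P$. By the variational principle, $\nu$ is an equilibrium state and $P_W=P$.

\emph{Uniqueness.} Let $\nu'\ne\nu$ be ergodic. Choose a continuous $\Phi$ and $\eps>0$ with $|\int\Phi\,d\nu'-\int\Phi\,d\nu|=3\eps$. Let $\cG'$ be the set of $(x,n)\in\cG$ with $|S_n\Phi(x)/n-\int\Phi\,d\nu|>\eps$. We claim that $P(\cG')<P$.

Let $F_r(z)$ be the value of $\Phi$ at a chosen point of $Y(z_{[-r,r]})$. Let $O_r(z)$ be the oscillation of $\Phi$ on that set. Set both to $0$ if the set is empty. These functions are local, and $\int O_r\,d\mu\to0$. Fix $r$ with $\int O_r\,d\mu<\eps/4$. Then $|\int F_r\,d\mu-\int\Phi\,d\nu|<\eps/4$.

Let $x\in\cG'_n\cap X(w)$ with $|w|=n$, and let $z\in[w]$. For $r\le i<n-r$ we have $|\Phi(f^ix)-F_r(\sigma^iz)|\le O_r(\sigma^iz)$. So, for large $n$, the average of $F_r$ or of $O_r$ along $z$ differs from its integral by more than $\eps/5$. Item (2) of Theorem \ref{thD} and Lemma \ref{l.press} prove the claim.

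Let $\cD$ be the set of $(x,n)$ with $|S_n\Phi(x)/n-\int\Phi\,d\nu'|<\eps$. There is $\eps'>0$ such that, for every segment of $\cD$, either $p+s\ge\eps'n$ or the middle piece lies in $\cG'$. Choose $P_1<P$ larger than $P(\cC)$ and $P(\cG')$. Repeat the argument for \eqref{e.split} in each of the two cases, with $\cG'$ in place of $\cG$ in the second. It gives
$$P(\cD)\le P-\eps'(P-P_1)<P .$$
By Birkhoff's theorem, $\nu'(\cD_n)\to1$. Katok's entropy formula \cite{Kat80} says that a set of $\nu'$-measure at least $1/2$ needs $e^{n(h_{\nu'}(f)-o(1))}$ balls $B_n(\cdot,\rho)$ to be covered, as $n\to\infty$ and then $\rho\to0$. With Birkhoff's theorem for $\phi$, it gives $h_{\nu'}(f)+\int\phi\,d\nu'\le P(\cD)<P$. So $\nu$ is the only ergodic equilibrium state, and hence the only one.

\emph{Bernoulli property.} The convergence $\beta(n)\to0$ means that the generating partition of $(\sigma,\mu)$ is weak Bernoulli. So this system is Bernoulli \cite{FO70}. The natural extension of $(f,\nu)$ is a factor of it, and factors of Bernoulli systems are Bernoulli \cite{Orn70}.
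\end{proof}

\section{Exponential Decay of Correlations and Central Limit Theorem}\label{s.decay}

Let $\Phi$ be $\alpha'$-H\"older. Put $F=\Phi\circ\pi$, and let $F_r$ be the local function defined above. By Lemma \ref{l.good} and \eqref{e.badprob},
\begin{equation}\label{e.approx}
\|F-F_r\|_{L^2(\mu)}\le C\|\Phi\|_{C^{\alpha'}}e^{-cr},
\end{equation}
where $C,c$ depend on $\alpha'$ but not on $\Phi$.

\begin{proof}[Proof of Theorem \ref{thB}]
Define $G$ and $G_r$ from $\Psi$ in the same way, and take $r=\lfloor n/4\rfloor$ with $n\ge4$. The functions $F_r$ and $G_r\circ\sigma^n$ depend on the coordinates up to $r$ and from $n-r$ onward, respectively. So their covariance is at most $\sup|\Phi|\sup|\Psi|\,\beta(n-2r-1)$ in absolute value. Conclude by \eqref{e.approx} and item (3) of Theorem \ref{thD}.
\end{proof}

We use Gordin's theorem \cite{Gor69} in the following form. Let $\cF_n$ be the $\sigma$-algebra generated by $z_{<n}$. Let $F\in L^2(\mu)$ have mean zero and satisfy
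$$\sum_{n\ge0}\|\E(F\mid\cF_{-n})\|_2+\sum_{n\ge0}\|F-\E(F\mid\cF_n)\|_2<\infty.$$
Then $S_nF/\sqrt n$ converges in law to a centered normal distribution, with variance $\lim\|S_nF\|_2^2/n$.

\begin{proof}[Proof of Theorem \ref{thC}]
The second series converges by \eqref{e.approx}. For the first, take $r=\lfloor n/2\rfloor$. The function $\E(F_r\mid\cF_{-n})-\int F_r\,d\mu$ is bounded, and its $L^1$ norm is at most $\sup|\Phi|\,\beta(n-r)$. So its $L^2$ norm decays exponentially, and \eqref{e.approx} applies again. This proves the convergence in law.

Theorem \ref{thB} gives $\|S_n\Phi\|_{L^2(\nu)}^2=n\varsigma^2+O(1)$. This identifies the variance, and shows that $\varsigma=0$ if and only if the sums $S_n\Phi$ are bounded in $L^2(\nu)$. They are bounded if $\Phi$ is an $L^2$ coboundary. Conversely, if they are bounded, any weak limit point $\Psi$ of $-\frac1n\sum_{k\le n}S_k\Phi$ satisfies $\Phi=\Psi\circ f-\Psi$.
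\end{proof}

\section{Expansive Systems and Systems Derived from Anosov}\label{s.appl}

\begin{proof}[Proof of Corollary \ref{c.bowen}]
By Fathi \cite{Fat89}, an expansive homeomorphism admits a compatible metric $d$ and constants $\lambda>1$, $\eps>0$ such that
$$\max\{d(fx,fy),\,d(f^{-1}x,f^{-1}y)\}\ge\min\{\lambda\,d(x,y),\,\eps\}\quad\text{for all }x,y.$$
Take $\delta<\eps$ and $y\in B_n(x,\delta)$, and put $d_k=d(f^kx,f^ky)$. For $0<k<n-1$ we have $\max\{d_{k-1},d_{k+1}\}\ge\lambda d_k$. Starting from any $k$ with $d_k>0$, the sequence therefore grows by a factor $\lambda$ at each step in one of the two directions. So $d_k\le\delta\lambda^{-\min(k,n-1-k)}$.

Thus (H2) holds with $\cG$ the collection of all segments. Specification at all scales does not depend on the compatible metric, so (H1) holds. Let $\cP$ and $\cS$ consist of the segments of length zero. Then $P(\cC)=-\infty$, which gives (H3).
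\end{proof}

\begin{proof}[Proof of Corollary \ref{c.DA}]
In \cite{CFT18,CFT19}, uniqueness is proved by constructing a decomposition $(\cP,\cG,\cS)$. The collection $\cG$ is defined by lower bounds on the proportion of time spent outside the region where the linear map was deformed. Three properties are established there:
\begin{itemize}
\item long segments of $\cG$ have specification, with a fixed gap, at a small scale $\delta$;
\item an orbit that stays close to a segment of $\cG$, at a scale larger than $\delta$, is exponentially close to it away from its ends (the Bowen property is deduced from this);
\item $P(\cP\cup\cS)<P$ for the potentials considered.
\end{itemize}
The last two are (H2) and (H3). The collection $\cG$ contains all segments that avoid the deformed region, and there are such segments of every length. So the first property and Remark \ref{r.gap} give (H1).
\end{proof}

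\end{document}
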